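# Columnar order in SU(N) antiferromagnets at large N

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest-neighbor SU($N$) Heisenberg antiferromagnet on $\mathbb Z^d$, $d\ge2$, with spins in the rectangular representation with $k$ columns and $m$ rows on one sublattice and in its conjugate on the other. For fixed $k$, $m$ proportional to $N$, and $N$ large, we prove that there are $2d$ distinct equilibrium states, in each of which the spins pair into near-singlets along a columnar dimer covering. This holds at zero temperature and up to temperatures of order $1/\log N$, and confirms a 1989 prediction of Read and Sachdev. The proof follows the scheme of Biskup, Chayes and Starr: chessboard estimates are applied to the quantum system, and the universal contour is controlled through the classical limit. In our case that limit has a continuum of ground states. The main estimate shows that the zero-point energy removes the degeneracy and obeys a Peierls condition.

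## 1. Introduction

A quantum antiferromagnet can lower its energy by ordering its spins, or by pairing them into singlets. In the second case the singlets may crystallize into a *valence-bond solid*, which preserves the spin symmetry and breaks the symmetry of the lattice. The standard models for this phenomenon are the SU($N$) Heisenberg antiferromagnets at large $N$. Affleck and Marston [1] found that they dimerize at $N=\infty$. The limit is highly degenerate, however: every dimer covering minimizes the energy [18], and so do continuous families of "box" states [10]. Read and Sachdev [17] considered the $1/N$ correction on the square lattice and predicted that it selects the four *columnar* coverings. Simulations support valence-bond order and reveal several competing phases at moderate $N$ [4, 20].

The published proofs of spontaneous dimerization that we know of, for nearest-neighbor SU($N$)- or O($N$)-invariant interactions, concern chains [2, 3, 6, 7, 16]. They rely on planar loop representations. In two dimensions, columnar order has been proved for quantum dimer models with a strong attractive potential [14], but there the classical part of the Hamiltonian already selects the pattern. Selection by zero-point energy is well understood for finitely many degrees of freedom [9], which does not by itself give long-range order.

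The purpose of this paper is to prove the Read–Sachdev prediction. We show: *for rectangular representations with a fixed number of columns and a number of rows proportional to $N$, the SU($N$) antiferromagnet on $\mathbb Z^d$, $d\ge2$, has columnar order at zero and low temperatures once $N$ is large.*

Our starting point is the idea of Biskup, Chayes and Starr [5]. Chessboard estimates reduce a Peierls argument to the probability that *all* blocks are bad, the so-called universal contour. This probability need only be known on the exponential scale, so it can be estimated in the classical limit provided by coherent states. In [5] this is done for spins of large magnitude $\mathcal S$ and for $\beta\ll\sqrt{\mathcal S}$.

Two changes are needed here. First, products of single-site coherent states cannot describe singlets. We use instead the coherent states of the *bond* operators, whose phase space consists of Hermitian matrices $Q$ with $Q^2=1$. Second, the classical energy does not distinguish the competing patterns, so we must go to the next order. In the singlet sector the Hamiltonian is an exact sum of squares, and the uncertainty principle bounds it below by a zero-point energy, in the spirit of Melin's inequality [15, 9]. This energy is a concave function of the square of a local matrix. A count of closed walks of length four then shows that it penalizes every departure from columnar order.

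Sect. 2 introduces the model and the tools, Sect. 3 states the results, and Sect. 4 proves them. Two technical estimates are deferred to the Appendix (Sect. 5).

## 2. Preliminaries

We fix $d\ge2$, $k\ge1$ and $\delta\in(0,\frac12]$, and consider integers $m,N$ with $\delta\le m/N\le1-\delta$. Put
$$g=2m/N-1,\qquad w=1-g^2\ge2\delta .$$
Unless indicated otherwise, constants $C$ depend only on $d,k,\delta$. Estimates as $N\to\infty$ are uniform in $m$. To prove them it suffices to consider sequences along which $g$ converges.

### 2.1. Spins and bond operators

An *orbital* is a pair $u=(x,i)$ of a site $x$ and a color $i\in\{1,\dots,k\}$. Let $\sigma_u=\sigma_x=\pm1$ be the parity of $x$. We call $u,v$ *adjacent*, written $u\sim v$, if their sites are nearest neighbors. Thus $u\not\sim v$ includes the case $u=v$. Each orbital carries fermions $c_{ua}$ with flavors $a=1,\dots,N$, and $\mathcal F_W$ denotes the Fock space of a finite set $W$ of orbitals. A set of sites is identified with the set of its orbitals. Define
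$$S_u^{ab}=c^\dagger_{ua}c_{ub}-\tfrac12\delta_{ab},\qquad S_x=\sum_iS_{(x,i)},\qquad q_{uv}=\frac2N\sum_ac^\dagger_{ua}c_{va}-\delta_{uv}.$$
Write $S_u\cdot S_v=\sum_{a,b}S_u^{ab}S_v^{ba}$ and $|A|^2=\frac12(A^\dagger A+AA^\dagger)$. The anticommutation relations give
$$S_u\cdot S_v=\frac N4+\frac{N^2}4\bigl(\delta_{uv}-|q_{uv}|^2\bigr).\tag{2.1}$$

The spin space $\mathcal H_\Lambda\subset\mathcal F_\Lambda$ is defined by the constraints
$$q_{uv}=g\sigma_u\delta_{uv}\quad\text{for all $u,v$ at the same site.}\tag{2.2}$$
It is a tensor product over sites. An even site carries the irreducible representation of SU($N$) with $m$ rows and $k$ columns, and an odd site carries its conjugate [17]. On the torus $\mathbb T_L$ of side $L\in8\mathbb N$, the Hamiltonian is
$$H_L=\frac1N\sum_{\langle x,y\rangle}S_x\cdot S_y .$$
Making the $S_x$ traceless only adds a constant. For $N=2$ this is the usual spin-$k/2$ antiferromagnet, and $k=1$, $m=N/2$ is the model of [1]. We write $\langle-\rangle_{L,\beta}$ for the Gibbs state on $\mathcal H_{\mathbb T_L}$, with $\beta=\infty$ understood as a limit.

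The *dimer operator* of an edge $e=\{x,y\}$ is
$$t_e=-\frac{4\,S_x\cdot S_y}{kwN^2}=\frac1{kw}\Bigl(\sum_{i,j}|q_{(x,i)(y,j)}|^2-\frac{k^2}N\Bigr).$$
On the spin space, $S_x\cdot S_x=\frac14kN(k+wN)$ by (2.1), and $(S_x+S_y)\cdot(S_x+S_y)\ge0$. Hence
$$-\frac k{wN}\le t_e\le1+\frac k{wN},\tag{2.3}$$
and the upper value is attained exactly when the two spins form a singlet.

We decompose the Hamiltonian into *star operators*, defined on the whole Fock space by
$$h_u=N\Bigl(1+g^2-2g\sigma_uq_{uu}-\sum_{v\sim u}|q_{uv}|^2\Bigr),\qquad K_L=\sum_{u\in\mathbb T_L}h_u .$$
On the spin space,
$$\sum_ih_{(x,i)}=kwN\Bigl(1-\sum_{e\ni x}t_e\Bigr)-2dk^2,\qquad K_L=8H_L+(kwN-2dk^2)L^d .\tag{2.4}$$

### 2.2. Coherent states and the classical limit

Let $\operatorname{Herm}(W)$ be the real space of Hermitian matrices indexed by $W$, with inner product $\operatorname{Tr}XY$. Put $q(X)=\sum_{u,v}X_{uv}q_{uv}$. Then
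$$[q(X),q(Y)]=\frac2N\,q([X,Y]).\tag{2.5}$$
A *polynomial* will mean a polynomial of fixed degree in finitely many $q_{uv}$, with bounded coefficients. By (2.5), commutators of polynomials have norm $O(N^{-1})$ and double commutators have norm $O(N^{-2})$.

Let $\mathcal S_W\subset\mathcal F_W$ be the space of *singlets*, that is, vectors annihilated by all $\sum_{u\in W}S_u^{ab}$. It is preserved by the $q_{uv}$. Summing (2.1) over $v$ gives
$$\sum_{v\in W}|q_{uv}|^2=1+\frac{|W|}N\qquad\text{on }\mathcal S_W .\tag{2.6}$$
Consequently, if $W$ contains $u$ and all orbitals adjacent to it,
$$h_u=-|W|+N\sum_{v\in W:\,v\not\sim u}|q_{uv}-g\sigma_u\delta_{uv}|^2\qquad\text{on }\mathcal S_W .\tag{2.7}$$
The following lemma allows us to reduce to singlets.

**Lemma 2.1.** *Let $A$ be a self-adjoint polynomial in the $q_{uv}$, $u,v\in W_0$. Let $W$ be the union of $W_0$ and a disjoint copy of it, whose orbitals are adjacent to nothing. Then every eigenvalue of $A$ on $\mathcal F_{W_0}$ is an eigenvalue on $\mathcal S_W$.*

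*Proof.* An eigenspace $R$ carries a representation of the total spin. The particle-hole transformation sends $S^{ab}$ to $-S^{ba}$, so the Fock space of the copy contains the dual representation $R^*$. The space $R\otimes R^*$ contains a singlet. ∎

Taking for $W_0$ the orbital $u$ and its neighbors, we obtain from (2.7) that
$$h_u\ge-2(2dk+1)\qquad\text{on the Fock space.}\tag{2.8}$$

If $Q\in\operatorname{Herm}(W)$ satisfies $Q^2=1$ and $\operatorname{Tr}Q=0$, the *coherent state* $|Q\rangle\in\mathcal S_W$ is the Slater determinant in which every flavor fills the $+1$ eigenspace of $Q$. It satisfies $\langle Q|q(X)|Q\rangle=\operatorname{Tr}XQ$. For a polynomial $A$, let $A(Q)$ be the value obtained by substituting $\operatorname{Tr}XQ$ for $q(X)$. As $N\to\infty$, every singlet behaves like a mixture of coherent states:

**Lemma 2.2.** *Fix $W$ and let $\psi_N\in\mathcal S_W$ be unit vectors. There are a subsequence and a probability measure $\mu$ on $\{Q\in\operatorname{Herm}(W):Q^2=1\}$ such that $\langle\psi_N,A\psi_N\rangle\to\int A(Q)\,\mu(dQ)$ for every polynomial $A$ with convergent coefficients.*

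*Proof.* Consider bounded sequences of operators on $\mathcal S_W$, modulo those tending to zero in norm. By (2.5), the $q(X)$ generate a separable commutative $C^*$-algebra. Each character has the form $q(X)\mapsto\operatorname{Tr}XQ$. Since $-1\le q(X)\le1$ for rank-one projections $X$, we have $\|Q\|\le1$. By (2.6), $\operatorname{Tr}Q^2=|W|$. Hence $Q^2=1$. Along a subsequence the expectations converge to a state of this algebra, which is a probability measure on its characters. ∎

For $Q\in\operatorname{Herm}(W)$, define the antisymmetric operator $J_QX=\frac{\mathrm i}2[Q,X]$ on $\operatorname{Herm}(W)$. Let $J_Q|_{\mathcal V}$ denote its compression to a subspace $\mathcal V$, and let $\|\cdot\|_1$ be the trace norm. We use Robertson's uncertainty relation [19] in the following form.

**Lemma 2.3.** *Let $\varphi$ be a unit vector, and define $Q$ by $\langle\varphi,q(X)\varphi\rangle=\operatorname{Tr}XQ$. For any orthonormal basis $(X_j)$ of $\mathcal V$ and any real numbers $y_j$,*
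$$N\sum_j\bigl\langle\varphi,(q(X_j)-y_j)^2\varphi\bigr\rangle\ge2\,\bigl\|J_Q|_{\mathcal V}\bigr\|_1 .$$

*Proof.* An orthogonal change of basis only rotates the vector $(y_j)$. We may thus assume that $J_Q|_{\mathcal V}$ consists of zeros and $2\times2$ blocks with off-diagonal entries $\pm r$. For such a block, the inequality $\langle A^2+B^2\rangle\ge|\langle[A,B]\rangle|$ and (2.5) give a contribution of at least $4r$. The block has trace norm $2r$. ∎

### 2.3. Chessboard estimates

Apply the particle-hole transformation at the odd sites. All sites then carry the same representation, by real matrices, and $S_x\cdot S_y$ becomes $-\sum_{a,b}S_x^{ab}S_y^{ab}$. In this picture $H_L$ is invariant under all lattice symmetries, which permute the $t_e$. A Hamiltonian of this real, ferromagnetic form has a Gibbs state that is reflection positive in all planes between sites ([11, 13]; see also [5, Sect. 2.2]).

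Let
$$D=\bigl\{\{x,x+\mathbf e_1\}:x_1\text{ even}\bigr\}.$$
The $2d$ images of $D$ under lattice symmetries are the *columnar coverings*. We regard $D$ as a copy of $\mathbb Z^d$, two dimers being neighbors if they differ by $\pm2\mathbf e_1$ or by $\pm\mathbf e_j$, $j\ge2$.

The operators $(t_e)_{e\in D}$ commute, so they have a joint law $\mathbb P_{L,\beta}$. They are real matrices, so this law is reflection positive in all planes between dimers. Tile the torus by *blocks* of $2\times\dots\times2$ dimers, and let $\mathcal B$ be a block event invariant under the reflections of the block. The chessboard estimate [12, 13] states that, for any $r$ distinct blocks,
$$\mathbb P_{L,\beta}(\mathcal B\text{ occurs in each of them})\le\mathfrak p^{\,r},\qquad\mathfrak p=\mathbb P_{L,\beta}(\mathcal B\text{ occurs in all blocks})^{2^{d+1}/L^d}.\tag{2.9}$$

## 3. Main results

### 3.1. Zero-point energy

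Deviations from columnar order will be measured by the Ising-type energy
$$F_L=\sum_{\{e,e'\}}f(t_e,t_{e'}),\qquad f(t,t')=t+t'-2tt',$$
where the sum is over neighboring dimers of $D$ in $\mathbb T_L$. It vanishes when $t_e$ is replaced by the indicator of any columnar covering. Put
$$e_*=-\frac{kwN}8-\frac{k^2}4\bigl(d+1-\sqrt{1+w}\,\bigr).$$

**Theorem 3.1.** *For every $\epsilon>0$ there are $N_0$ and $L_0$ such that, for $N\ge N_0$ and $L\ge L_0$, we have on the spin space*
$$H_L\ge(e_*-\epsilon)L^d+\frac\delta{16d}F_L\qquad\text{and}\qquad\min\operatorname{spec}H_L\le(e_*+\epsilon)L^d .$$

Since $F_L\ge-CL^d/N$, the ground-state energy per site is $e_*+o(1)$ as $N\to\infty$.

### 3.2. Absence of clustering and phase coexistence

Let $\omega$ be any subsequential limit of $\langle-\rangle_{L,\beta}$ as $L\to\infty$. It is a KMS state, or a ground state if $\beta=\infty$ [8], and it has all the symmetries of the Hamiltonian.

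**Theorem 3.2.** *For every $\epsilon>0$ there are $N_0$ and $\beta_0$ such that the following holds for $N\ge N_0$ and $\beta_0\log N\le\beta\le\infty$. For every such limit $\omega$ and any two edges $e,e'$ of the same columnar covering,*
$$\Bigl|\omega(t_e)-\frac1{2d}\Bigr|\le\epsilon\qquad\text{and}\qquad\Bigl|\omega(t_et_{e'})-\frac1{2d}\Bigr|\le\epsilon .$$

Clustering would instead force $\omega(t_et_{e'})$ to be near $(2d)^{-2}$ for distant edges. Our principal result identifies the coexisting states.

**Theorem 3.3 (Columnar order).** *For every $\epsilon>0$ there are $N_0$ and $\beta_0$ such that the following holds for $N\ge N_0$ and $\beta_0\log N\le\beta\le\infty$. For each of the $2d$ columnar coverings $D'$ there is a KMS state $\omega^{D'}$ at inverse temperature $\beta$ (a ground state if $\beta=\infty$), invariant under SU($N$) and under translations by $2\mathbb Z^d$, such that*
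$$\bigl|\omega^{D'}(t_e)-\mathbf 1_{\{e\in D'\}}\bigr|\le\epsilon\qquad\text{for every edge }e .$$

**Remarks 3.4.**

1. The pattern does not depend on $k$. For $k\ge2$ the classical ground states also include patterns that spread the $k$ valence bonds of a site over several edges. Some of these appear in simulations at moderate $N$ [20], but the zero-point energy disfavors all of them.
2. The KMS state is unique at high temperature [8], so the model undergoes a phase transition at positive temperature.
3. We do not treat fixed $m$, and we do not prove a spectral gap or decay of spin correlations. The proof uses compactness and gives no explicit value of $N_0$.

## 4. Proofs

We prove the lower bound of Theorem 3.1 in Sect. 4.1, estimate the universal contour in Sect. 4.2, and deduce Theorems 3.2 and 3.3 in Sects. 4.3 and 4.4. It is convenient to work with $K_L$. Put
$$h_*=k^2\bigl(2\sqrt{1+w}-4d-2\bigr)<-1,\qquad c=\frac\delta{2d}.$$
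By (2.4), Theorem 3.1 is equivalent, after rescaling $\epsilon$, to
$$K_L\ge(h_*-\epsilon)L^d+cF_L,\qquad E_0:=\min\operatorname{spec}K_L\le(h_*+\epsilon)L^d\tag{4.1}$$
on the spin space. The second inequality is proved in Sect. 5.1.

### 4.1. Lower bound on the energy

Let $\Lambda$ be a cube of even side $\ell$ that is a union of dimers of $D$. Let $\Lambda^\circ$ consist of the sites all of whose neighbors lie in $\Lambda$. Let $F_\Lambda$ collect the terms $f(t_e,t_{e'})$ with both dimers in $\Lambda$.

**Proposition 4.1.** *For fixed $\ell$ and $N\to\infty$, we have on $\mathcal F_\Lambda$*
$$A:=\sum_{u\in\Lambda^\circ}h_u-cF_\Lambda\ge h_*\ell^d-C\ell^{d-1}-o(1).$$

The proof uses an exact formula for the zero-point energy of a classical ground state. We regard $\sigma$ as a diagonal matrix.

**Lemma 4.2.** *Let $I$ be a finite set of orbitals. Let $B\subset\operatorname{Herm}(I)$ be the subspace of matrices supported on adjacent pairs, and $P$ the orthogonal projection onto $B$. Let $U\in B$ satisfy $U^2=1$, and put $Q=g\sigma+\sqrt w\,U$. Then the eigenvalues of the operator $TX=P(UXU)$ on $B$ come in pairs $\pm\tau_j$ with $\tau_j\in[0,1]$, $1\le j\le\frac12\dim B$, and*
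$$2\bigl\|J_Q|_{B^\perp}\bigr\|_1=|I|^2+4\sum_j\bigl(\zeta(\tau_j)-2\bigr),\qquad\zeta(\tau)=\sqrt{1+w\sqrt{1-\tau^2}} .$$

*Proof.* All matrices in $B$ anticommute with $\sigma$. Hence $Q^2=1$, and $\operatorname{Tr}\sigma=\operatorname{Tr}Q=0$. With $J=J_Q$ we have $J^2=-\Pi$, where $\Pi X=\frac12(X-QXQ)$ is a projection of rank $|I|^2/2$. For $z>0$,
$$(z-J)^{-1}=\frac{z^2+1-\Pi+zJ}{z(z^2+1)} .$$

The map $\kappa X=\mathrm i\sigma X$ is an isometry of $B$ with $\kappa^2=-1$, and it anticommutes with the symmetric contraction $T$. So $B$ splits into orthogonal planes spanned by pairs $X,\kappa X$, on which $T=\operatorname{diag}(\tau_j,-\tau_j)$. Matrices commuting with $\sigma$ are orthogonal to $B$. Therefore, on $B$,
$$PJP=g\kappa,\qquad P(1-\Pi)P=\tfrac w2(1+T).$$
On the $j$-th plane, the determinant of $P(z^2+1-\Pi+zJ)P$ is thus
$$z^4+z^2+\tfrac14w^2(1-\tau_j^2)=(z^2+r_{j+}^2)(z^2+r_{j-}^2),$$
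where $r_{j\pm}\ge0$ and $r_{j+}+r_{j-}=\zeta(\tau_j)$.

Jacobi's formula for complementary minors reads
$$\det(z-J|_{B^\perp})=\det(z-J)\,\det{}_B\bigl(P(z-J)^{-1}P\bigr).$$
Up to a power of $z$, the right side equals
$$(z^2+1)^{|I|^2/4-\dim B}\prod_j(z^2+r_{j+}^2)(z^2+r_{j-}^2).$$
The trace norm of an antisymmetric matrix is the sum of the moduli of the roots of its characteristic polynomial. The formula follows. ∎

*Proof of Proposition 4.1.* Let $W$ be the doubling of $\Lambda$ from Lemma 2.1, and put $n=|W|$. It suffices to bound the lowest eigenvalue $a_N$ of $A$ on $\mathcal S_W$. We may pass to subsequences, and since $h_*<0$ we may assume $a_N\le0$. Below, $g$ and $w$ take their limiting values in all classical expressions.

*Step 1: Localization at a classical ground state.* Let $\psi_N$ be corresponding normalized eigenvectors, with limiting measure $\mu$ as in Lemma 2.2. Fix $Q$ in the support of $\mu$. By (2.7), the squares appearing there have expectation $O(1/N)$. Hence
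$$Q^2=1,\qquad Q_{uv}=g\sigma_u\delta_{uv}\quad\text{for }u\in\Lambda^\circ,\ v\not\sim u.\tag{4.2}$$
Let $(X_j)$ be an orthonormal basis of $\operatorname{Herm}(W)$, and put
$$p_r=\Bigl(5n-\sum_j\bigl(q(X_j)-\operatorname{Tr}X_jQ\bigr)^2\Bigr)^r.$$
Since $A/N$ is a polynomial, for fixed $r$ we have the localization identity
$$\langle p_r\psi_N,(A-a_N)p_r\psi_N\rangle=\tfrac12\langle\psi_N,[p_r,[A,p_r]]\psi_N\rangle=O(1/N).$$
The normalized vectors $p_r\psi_N$ have limiting measure proportional to $p_r^2\mu$. On involutions, the classical value of $p_1$ is positive and is maximal only at $Q$. So these measures converge to the point mass at $Q$ as $r\to\infty$. Letting $r$ grow slowly with $N$, we obtain unit vectors $\varphi_N\in\mathcal S_W$ with energy $a_N+o(1)$ whose limiting measure is that point mass. In the rest of the proof, $\langle-\rangle$ denotes expectation in $\varphi_N$.

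*Step 2: An invariant set of orbitals.* For a lattice unit vector $\mathbf v$, let $R_{\mathbf v}$ be the part of $Q$ made of the $k\times k$ blocks $Q_{x+\mathbf v,x}$. Suppose that $x$ and $x+\mathbf v+\mathbf v'$ lie in $\Lambda^\circ$ and $\mathbf v'\ne-\mathbf v$. By (4.2), on vectors supported at $x$,
$$R_{\mathbf v}R_{\mathbf v'}+R_{\mathbf v'}R_{\mathbf v}=0 .$$
In particular $R_{\mathbf v}^2=0$ there.

Call $x$ *deep* if $x+[-3,3]^d\subset\Lambda$. A product of the $R$'s, applied to a vector at a deep site $x$, follows a lattice path. We claim that the result vanishes if the path leaves $x+[-1,1]^d$. Indeed, let $\mathbf v$ be the first step that does so. The preceding step along the same axis was also $\mathbf v$. Anticommuting past the transverse steps in between produces $R_{\mathbf v}^2=0$, and all sites involved lie in $x+[-2,2]^d\subset\Lambda^\circ$.

The span of all vectors so obtained, including those from empty products, is therefore invariant under $Q$. It is a direct sum of subspaces at single sites of $\Lambda^\circ$. The operators $\sum_ih_{(x,i)}$ and $t_e$ do not depend on the choice of color basis at each site. After changing these bases, the span is $\mathbb C^I$ for a set of orbitals $I\subset\Lambda^\circ$ that contains all deep sites. Thus
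$$Q=Q_I\oplus Q_{I^c},\qquad Q_I=g\sigma+\sqrt w\,U,$$
with $I^c=W\setminus I$ and $U$ as in Lemma 4.2. By (2.8), the $h_u$ with $u\in\Lambda^\circ\setminus I$ contribute at least $-C\ell^{d-1}$.

*Step 3: The uncertainty principle.* Sum (2.7) over $u\in I$. The terms with $v\in I$ form a sum as in Lemma 2.3, with $\mathcal V=B^\perp\subset\operatorname{Herm}(I)$. The terms with $v\in I^c$ form one half of such a sum, for the space $\mathcal V'$ of Hermitian matrices supported on non-adjacent pairs with one member in $I$ and one in $I^c$.

If adjacent pairs are also allowed in $\mathcal V'$, then $J_Q$ preserves this space and has singular values $0$ and $1$ on it. Since $\operatorname{Tr}Q_I=0$, exactly $|I||I^c|$ of them equal $1$. Excluding the adjacent pairs removes at most $C\ell^{d-1}$ dimensions, and each dimension lowers the trace norm by at most $2$. Lemmas 2.3 and 4.2, with continuity in $Q$, now give
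$$\sum_{u\in I}\langle h_u\rangle\ge-|I|n+|I||I^c|+|I|^2+4\sum_j\bigl(\zeta(\tau_j)-2\bigr)-C\ell^{d-1}-o(1).$$
The first three terms cancel. Moreover, $\zeta$ is a concave function of $\tau^2\in[0,1]$, so
$$\zeta(\tau)\ge\sqrt{1+w}-\bigl(\sqrt{1+w}-1\bigr)\tau^2 .$$
There are $dk^2\ell^d+O(\ell^{d-1})$ indices $j$, and $2\sum_j\tau_j^2=\operatorname{Tr}T^2$. Hence
$$\sum_{u\in I}\langle h_u\rangle\ge4dk^2\bigl(\sqrt{1+w}-2\bigr)\ell^d-2\bigl(\sqrt{1+w}-1\bigr)\operatorname{Tr}T^2-C\ell^{d-1}-o(1).\tag{4.3}$$

*Step 4: Counting walks.* For an edge $e=\{x,y\}$ of $\mathbb Z^d$, let $\bar t_e=k^{-1}\|U_{xy}\|_{\rm HS}^2$, with $U$ extended by zero. Since $U^2=1$, we have $\sum_{e\ni x}\bar t_e\le1$, with equality at deep sites. On edges between deep sites, $\bar t_e$ is the classical value $t_e(Q)$. Computing in the basis of matrix units,
$$\operatorname{Tr}T^2=\sum_{u\sim v,\ u'\sim v'}|U_{u'u}|^2|U_{vv'}|^2=k^2\sum_{x\sim y\sim y'\sim x'\sim x}\bar t_{\{x',x\}}\,\bar t_{\{y,y'\}} .$$
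A closed walk in the last sum has $x'=y$, or has $y'=x$, or goes around a plaquette. Let $\sum_\parallel$ denote the sum over unordered pairs $\{e,e'\}$ of opposite edges of a plaquette. Then
$$k^{-2}\operatorname{Tr}T^2=2\sum_x\Bigl(\sum_{e\ni x}\bar t_e\Bigr)^2-2\sum_e\bar t_e^{\,2}+4\sum\nolimits_\parallel\bar t_e\bar t_{e'} .$$
Each edge belongs to $2(d-1)$ such pairs, and $\sum_e\bar t_e=\frac12\ell^d+O(\ell^{d-1})$. Completing the squares gives
$$k^{-2}\operatorname{Tr}T^2=(2d-1)\ell^d-2(2d-3)\sum_e\bar t_e(1-\bar t_e)-2\sum\nolimits_\parallel(\bar t_e-\bar t_{e'})^2+O(\ell^{d-1}).$$
Define
$$\mathcal D=\sum_e\bar t_e(1-\bar t_e)+\sum\nolimits_\parallel(\bar t_e-\bar t_{e'})^2.$$
As $2d-3\ge1$ and $4(\sqrt{1+w}-1)\ge w\ge2\delta$, inequality (4.3) becomes
$$\sum_{u\in I}\langle h_u\rangle\ge h_*\ell^d+2\delta\,\mathcal D-C\ell^{d-1}-o(1).\tag{4.4}$$

It remains to compare $\mathcal D$ with $F_\Lambda(Q)$. We have
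$$f(t,t')=(t-t')^2+t(1-t)+t'(1-t').$$
Dimers that are neighbors in a transverse direction are opposite edges of a plaquette, so their terms already appear in $\mathcal D$. For the remaining neighbors $e=\{y-\mathbf e_1,y\}$ and $e'=\{z,z+\mathbf e_1\}$, with $z=y+\mathbf e_1$ and all sites deep, subtract the sum rules at $y$ and $z$:
$$\bar t_e-\bar t_{e'}=\sum_{\mathbf v\perp\mathbf e_1}\bigl(\bar t_{\{z,z+\mathbf v\}}-\bar t_{\{y,y+\mathbf v\}}\bigr).$$
This sum has $2(d-1)$ terms, and each pair of opposite edges occurs in at most two such sums. The Cauchy–Schwarz inequality yields $F_\Lambda(Q)\le4d\,\mathcal D+C\ell^{d-1}$. Since $\langle F_\Lambda\rangle\to F_\Lambda(Q)$ and $4dc=2\delta$, the proposition follows from (4.4). ∎

*Proof of the lower bound in (4.1).* Place $\lfloor L/\ell\rfloor^d$ disjoint cubes in the torus and apply Proposition 4.1 to each. There remain $O(L^d/\ell+\ell L^{d-1})$ terms of $K_L-cF_L$, each bounded below by a constant by (2.8) and (2.3). Choose $\ell$ large, and then $N_0$ and $L_0$. ∎

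### 4.2. The universal contour

We now turn (4.1) into an exponential bound. The thermal input is the following estimate, proved in Sect. 5.2.

**Lemma 4.3.** *For $N\ge3$ and $b=\log N$, the trace over the Fock space of $\mathbb T_L$ satisfies $\operatorname{Tr}e^{-bK_L}\le N^{CL^d}$.*

The next proposition takes the place of the matrix-element bound of [5]. Its proof uses Agmon-type weights and is related to the exponential localization of [13].

**Proposition 4.4.** *For every $\lambda>0$ there are $N_0,\beta_0,L_0$ such that, for $N\ge N_0$, $\beta_0\log N\le\beta\le\infty$ and $L\ge L_0$,*
$$\bigl\langle e^{\lambda F_L}\bigr\rangle_{L,\beta}\le e^{L^d}\qquad\text{and}\qquad\langle K_L\rangle_{L,\beta}\le CL^d .$$

*Proof.* Put $s=\lambda/c$ and apply (4.1) with $\epsilon=\min\{1,1/(6s)\}$. Let $V=e^{\lambda'F_L/2}$ with $0\le\lambda'\le\lambda$. The terms of $F_L$ commute, so only boundedly many of them enter $Vt_eV^{-1}$. The first-order term in $\lambda'$ cancels in $Vt_eV^{-1}+V^{-1}t_eV$, and double commutators are $O(N^{-2})$. By Taylor's formula and (2.4),
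$$\bigl\|\tfrac12(VK_LV^{-1}+V^{-1}K_LV)-K_L\bigr\|\le C(\lambda)L^d/N\le\epsilon L^d$$
for large $N$.

Let $\psi$ be a unit eigenvector of $K_L$ with eigenvalue $E$, and put $\chi=V\psi/\|V\psi\|$. Since $VK_LV^{-1}\chi=E\chi$, we get $\langle\chi,K_L\chi\rangle\le E+\epsilon L^d$. Both parts of (4.1) then give
$$\frac{d}{d\lambda'}\log\langle\psi,e^{\lambda'F_L}\psi\rangle=\langle\chi,F_L\chi\rangle\le\frac{E-E_0+3\epsilon L^d}c .$$
Integrate over $\lambda'$ and average over the eigenvectors. With $b=\beta/8$ and $Z(b)=\operatorname{Tr}e^{-b(K_L-E_0)}$ on the spin space, this yields
$$\bigl\langle e^{\lambda F_L}\bigr\rangle_{L,\beta}\le e^{L^d/2}\,\frac{Z(b-s)}{Z(b)} .$$

The function $\log Z$ is convex and nonnegative. Lemma 4.3 and $E_0\le0$ give $\log Z(\log N)\le CL^d\log N$. For $b-s\ge\log N$, therefore,
$$\log\frac{Z(b-s)}{Z(b)}\le\frac{s\,CL^d\log N}{b-\log N},\qquad\langle K_L-E_0\rangle_{L,\beta}\le\frac{CL^d\log N}{b-\log N}.$$
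Both claims follow once $\beta_0$ is large. The case $\beta=\infty$ is obtained as a limit. ∎

### 4.3. Peierls argument

*Proof of Theorem 3.2.* By symmetry it suffices to consider $D$. Let $\lambda$ be large, and take $N,\beta,L$ as in Proposition 4.4. For $e\in D$, let $s_e$ be the spectral projection $\mathbf 1_{\{t_e>1/2\}}$. Since $f(t,t')=\frac12-2(t-\frac12)(t'-\frac12)$, the bounds (2.3) imply
$$f(t_e,t_{e'})\ge|t_e-s_e|-C/N,\qquad f(t_e,t_{e'})\ge\tfrac12\quad\text{if }s_e\ne s_{e'} .\tag{4.5}$$

Call a block *bad* if $s_e$ is not constant on it. If all $L^d/2^{d+1}$ blocks are bad, then (4.5) gives $F_L\ge L^d/2^{d+3}$ for large $N$. By Proposition 4.4 and Markov's inequality, the universal contour in (2.9) satisfies
$$\mathfrak p\le\exp(2^{d+1}-\lambda/4).$$

Call a bond of the dimer lattice *broken* if $s$ differs at its two ends. Each bond lies in a block of the given tiling or of its diagonal shift, and a block contains $d2^{d-1}$ bonds. By (2.9), any $r$ given bonds are all broken with probability at most $\eta^r$, where
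$$\eta=\exp\bigl((2^{d+1}-\lambda/4)/(d2^d)\bigr).$$
This bound passes to the limit state $\omega$.

If $s_e\ne s_{e'}$, then $e$ and $e'$ are separated by a minimal cutset of broken bonds. Minimal cutsets of $\mathbb Z^d$ are connected, when bonds on a common plaquette are regarded as adjacent [21]. At most $C^r$ connected sets of $r$ bonds contain a given bond. For small $\eta$, there is therefore almost surely no infinite connected set of broken bonds. The cutset is then finite and surrounds $e$ or $e'$, so
$$\omega\bigl((s_e-s_{e'})^2\bigr)\le2\sum_{r\ge1}r(C\eta)^r\qquad\text{for all }e,e'\in D.\tag{4.6}$$

Jensen's inequality and Proposition 4.4 give $\langle F_L\rangle_{L,\beta}\le L^d/\lambda$. Together with (4.5) and translation invariance, this implies
$$\omega(|t_e-s_e|)\le2/\lambda+C/N .\tag{4.7}$$
Finally, $|\langle K_L\rangle_{L,\beta}|\le CL^d$ by (2.8) and Proposition 4.4. Hence (2.4) and lattice symmetry give
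$$\omega(t_e)=\frac1{2d}+O(1/N).\tag{4.8}$$
By (4.6) and (4.7), $\omega(t_et_{e'})$ is as close to $\omega(t_e)$ as we wish once $\lambda$ and $N$ are large. This proves the theorem. ∎

### 4.4. Construction of the ordered states

*Proof of Theorem 3.3.* We condition on a spatial average, as in [5, Sect. 4.3]. Let $\bar s_M$ be the average of $s_e$ over the dimers of $D$ in a cube of side $M$ centered at the origin. Then $0\le\bar s_M\le1$, and $\|[\bar s_M,A]\|\to0$ as $M\to\infty$ for every quasilocal $A$. Along a subsequence, define
$$\omega^D(A)=\lim_{M\to\infty}\frac{\omega(\bar s_MA)}{\omega(s_e)},\qquad e\in D.$$
The denominator is positive by (4.7) and (4.8). Asymptotic commutativity shows that $\omega^D$ is a state and that $\omega^D\le\omega/\omega(s_e)$. It inherits SU($N$) invariance and $2\mathbb Z^d$-periodicity.

Let $\beta<\infty$, and let $A'$ be analytic for the time evolution $\alpha_t$. The KMS condition for $\omega$ gives
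$$\omega\bigl(\bar s_MA\,\alpha_{\mathrm i\beta}(A')\bigr)=\omega(A'\bar s_MA)=\omega(\bar s_MA'A)+o(1),$$
so $\omega^D$ is a KMS state. For $\beta=\infty$, the ground states form a face of the state space [8, Sect. 5.3.3]. Since $\omega^D$ is dominated by a multiple of $\omega$, it is a ground state.

By (4.6)–(4.8), $\omega^D(t_e)$ is arbitrarily close to $1$ for $e\in D$, once $\lambda$ and $N$ are large. By (2.4) and (2.8),
$$\sum_{e\ni x}t_e\le1+C/N$$
at every site. Together with (2.3), this forces $\omega^D(t_e)$ to be close to $0$ for $e\notin D$. The other states are the images of $\omega^D$ under lattice symmetries. ∎

## 5. Appendix

### 5.1. Technical claims: The trial state

Here we prove the upper bound in (4.1). Let $\Lambda$ be a cube as in Sect. 4.1, and put $n=k\ell^d$. Define $h_u^\Lambda\ge h_u$ by omitting the neighbors outside $\Lambda$. For sites $x,y$, put
$$Z_{xy}=N\sum_{i,j}|q_{(x,i)(y,j)}|^2.$$
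By (2.6) and (2.2), on $\mathcal H_\Lambda\cap\mathcal S_\Lambda$,
$$\sum_{u\in\Lambda}h_u^\Lambda=-n^2+2\sum_{\{e,e'\}}\ \sum_{x\in e,\ y\in e',\ x\not\sim y}Z_{xy},\tag{5.1}$$
where $\{e,e'\}$ runs over all pairs of distinct dimers of $D$ in $\Lambda$.

It suffices to find a unit vector in this space on which (5.1) is at most $h_*\ell^d+C\ell^{d-1}+o(1)$. Indeed, we can place that vector on $\lfloor L/\ell\rfloor^d$ cubes and two-site singlets on the remaining dimers. Each remaining dimer contributes at most $-4k^2<0$, and the bound follows by taking $\ell$, and then $N$ and $L$, large.

*The reference vector.* Let $\nu=m/N$. Put $(p_x,p'_x)=(\sqrt\nu,\sqrt{1-\nu})$ at even sites and $(p_x,p_x')=(\sqrt{1-\nu},-\sqrt\nu)$ at odd sites. Let $\Phi$ be the coherent state that fills, for each dimer and each color, the one-particle state with amplitudes $p_x$. Let $\phi$ be its one-flavor factor.

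For $\theta=(\theta_e)$ with $\theta_e\in\mathrm U(k)$, let $\hat\theta$ rotate the colors at the even site of each dimer $e$. With Haar measure $d\theta$, the operator
$$\Pi_0=\int\chi(\theta)\,\hat\theta\,d\theta,\qquad\chi(\theta)=\prod_e(\det\theta_e)^{-m},$$
projects onto the constraints (2.2) at the even sites. On $\Phi$, the sum of $q_{(x,i)(x,j)}$ over the two sites of a dimer vanishes. Hence $\Pi_0\Phi$ also satisfies the constraints at the odd sites, and $\Pi_0\Phi\in\mathcal H_\Lambda\cap\mathcal S_\Lambda$. By (2.1), the $Z_{xy}$ commute with $\Pi_0$ and preserve this space.

*A central limit theorem.* For $u,v$ in different dimers, put $\xi_{uv}=\sqrt N\,q_{uv}$. We claim that, for any product $O$ of $r$ such operators, the ratio $\langle\Phi,\Pi_0O\Phi\rangle/\langle\Phi,\Pi_0\Phi\rangle$ converges to the value given by Wick's rule, with the two-point function of $\Phi$.

Let $G(\theta)=\langle\phi,\hat\theta\phi\rangle=\prod_e\det(\nu\theta_e+1-\nu)$. Then $|G|<1$ unless $\theta=1$. For $\theta_e=e^{\mathrm iY_e}$ near the identity,
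$$\chi G^N=\exp\Bigl(-\frac{wN}8\sum_e\operatorname{Tr}Y_e^2+O(N|Y|^3)\Bigr).$$
By Laplace's method, $\int\chi G^N$ is positive and comparable to $\int|G|^{N-j}$ for each fixed $j$, and the latter integral concentrates at $\theta=1$.

Now expand $O$ over flavors, and partition its $r$ factors into classes of equal flavor. A partition with $j$ classes contributes $2^rN^{j-r/2}(1+o(1))\,G^{N-j}$ times a product of $j$ bounded one-flavor matrix elements. A class of size one gives zero, because $\hat\theta$ conserves the particle number of each dimer. Among the other partitions, only pairings survive as $N\to\infty$, and they are evaluated at $\theta=1$. This proves the claim.

The two-point function is that of independent bosons in their vacuum. For each pair of dimers $\{e,e'\}$ there are modes $b_{ij},b'_{ij}$ such that, for $x\in e$ and $y\in e'$,
$$\xi_{(x,i)(y,j)}=2p_xp'_y\,b_{ij}+2p'_xp_y\,b'^{\,\dagger}_{ij}.$$

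*The quadratic problem.* For one pair of dimers, put
$$L_0=\sum_{i,j}\bigl(b_{ij}^\dagger b_{ij}+b'^{\,\dagger}_{ij}b'_{ij}+1\bigr),\qquad L_+=\sum_{i,j}b_{ij}^\dagger b'^{\,\dagger}_{ij},\qquad L_1=L_++L_+^\dagger .$$
Let $\mathcal K$ be the span of the vectors $L_+^r|0\rangle$, $r\ge0$. On $\mathcal K$,
$$Z_{xy}=\begin{cases}w(L_0+L_1),&\sigma_x=\sigma_y,\\ (2-w)L_0-wL_1,&\sigma_x\ne\sigma_y.\end{cases}$$
If $j\in\{0,1,2\}$ lattice edges join the two dimers, their contribution to (5.1) is therefore
$$2\bigl(4-j(2-w)\bigr)L_0+2jw\,L_1 .$$
The squeezed states proportional to $\exp(-\tanh(\rho)L_+)|0\rangle$ have $\langle L_0\rangle=k^2\cosh2\rho$ and $\langle L_1\rangle=-k^2\sinh2\rho$. Truncating them and optimizing over $\rho$, we find vectors in $\mathcal K$ with energy arbitrarily close to
$$8k^2\quad(j=0),\qquad4k^2\sqrt{1+w}\quad(j=1),\qquad0\quad(j=2).$$

For $\sigma_x\ne\sigma_y$, the operator $Z_{xy}$ is tridiagonal on $\mathcal K$ with nonzero off-diagonal entries. Hence every vector of $\mathcal K$ is a polynomial in $Z_{xy}$ applied to $|0\rangle$. Choose such a polynomial for each pair of dimers, and apply their product to $\Pi_0\Phi$. By the central limit theorem, the resulting vector realizes all these energies simultaneously as $N\to\infty$.

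There are $\ell^d(\ell^d-2)/8$ pairs of dimers. Up to $O(\ell^{d-1})$, the number with $j=1$ is $\ell^d/2$ and the number with $j=2$ is $(d-1)\ell^d/2$. The expectation of (5.1) is thus, within $C\ell^{d-1}+o(1)$,
$$-n^2+(n^2-2k^2\ell^d)-k^2\ell^d\bigl(4-2\sqrt{1+w}+4(d-1)\bigr)=h_*\ell^d .$$
This completes the proof of Theorem 3.1. ∎

### 5.2. Technical claims: The partition function

*Proof of Lemma 4.3.* Let $X_1,\dots,X_M$, with $M=2dk^2L^d$, be the standard orthonormal basis of the Hermitian matrices supported on adjacent pairs. Put $A_j=q(X_j)$ and $n=kL^d$. For $y\in\mathbb R^M$, set $Y=g\sigma+\sum_jy_jX_j$ and
$$K^y:=K_L+N\sum_j(A_j-y_j)^2=N\bigl(n+\operatorname{Tr}Y^2-2q(Y)\bigr).$$
This is a free-fermion Hamiltonian. If $\lambda_i$ are the eigenvalues of $Y$, then for $b=\log N$,
$$\operatorname{Tr}e^{-bK^y}=\prod_i\bigl(e^{-b(1-\lambda_i)^2}+e^{-b(1+\lambda_i)^2}\bigr)^N\le(1+e^{-b})^{Nn}\le e^n .\tag{5.2}$$

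Let $\rho$ be the Gibbs state of $K_L$ on the Fock space at inverse temperature $b$. Measure $A_1,\dots,A_M$ in turn, using the Kraus operators
$$G_j(y_j)=(N/2\pi)^{1/4}\,e^{-N(A_j-y_j)^2/4}.$$
Averaged over its outcome, the $j$-th measurement is the channel $\mathcal E_j(O)=\mathbb E\,[e^{\mathrm i\vartheta A_j}Oe^{-\mathrm i\vartheta A_j}]$, where $\vartheta$ is a centered Gaussian of variance $N/4$. Thus $\mathcal E_j$ is a contraction, it does not decrease entropy, and
$$\|\mathcal E_j(O)-O\|\le\frac N8\bigl\|[A_j,[A_j,O]]\bigr\| .\tag{5.3}$$

By (5.3) and a telescoping sum, the measurements change the mean of $K_L$ by at most $CL^d$. Immediately after the $j$-th measurement, $N(A_j-y_j)^2$ has mean $1$, and $\mathbb E|y_j|\le C$. Only boundedly many $A_i$ fail to commute with $A_j$, so (5.3) shows that the final mean of $N(A_j-y_j)^2$ is at most $C$.

Round each $y_j$ to the grid $N^{-1/2}\mathbb Z$. The last bound persists, and the rounded outcome has Shannon entropy at most $CM\log N$. Let $\rho_y$ be the final state conditioned on the rounded outcome $y$. The entropy of a mixture is at most the mean entropy plus the Shannon entropy of the weights. Writing $\operatorname{Ent}$ for the von Neumann entropy, we conclude that
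$$\log\operatorname{Tr}e^{-bK_L}=\operatorname{Ent}(\rho)-b\operatorname{Tr}\rho K_L\le\mathbb E\bigl[\operatorname{Ent}(\rho_y)-b\operatorname{Tr}\rho_yK^y\bigr]+CL^d\log N .$$
By the Gibbs variational principle and (5.2), the expectation is at most $n$. ∎
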